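# The telescope conjecture fails for finite groups, Weyl algebras, and all smooth projective varieties of dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a smashing subcategory to any two endomorphisms $a,b$ of a compact object with $ba=0$, and give a criterion for it not to be generated by compact objects. We deduce that the telescope conjecture fails for stable module categories of finite groups, which disproves the telescope conjecture for module categories of Krause and Solberg. It also fails for every smooth projective variety of dimension at least three, for all Weyl algebras of characteristic zero beyond the first, and for an algebra of dimension ten. On the positive side, it holds for smooth curves, and every flat epimorphism of arbitrary rings is silting.

## 1. Introduction

Šťovíček [Š2] proved that every flat epimorphism of commutative rings is silting. Such an epimorphism is therefore obtained by inverting a map of projective modules whose divisibility class is determined by finitely presented data. Behind this result lies a general question: is every localization that commutes with direct sums determined by finite data? For a compactly generated triangulated category $\mathcal T$, its precise form is the telescope conjecture of Bousfield and Ravenel.

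> **(TC)** Every smashing subcategory of $\mathcal T$ is generated by compact objects of $\mathcal T$.

### Previous results

TC holds for the derived categories of commutative noetherian rings [Ne1] and of hereditary rings [KŠ]. It also holds for Dynkin quivers over commutative noetherian rings [AS] and for finite quivers over commutative artinian rings [HS].

The weaker version for smashing *tensor ideals* holds for noetherian schemes [AJS, BF] and for stable module categories of finite groups [BIK]. The latter result gives TC itself for $p$-groups. Antieau [An] records $\mathbb P^1$ as the only non-affine variety for which TC itself was known.

Krause and Solberg translated TC for self-injective algebras into a statement about modules, and conjectured it for all artin algebras [KS, Conjecture 7.9]. In the formulation of [Š1] it reads as follows.

> **(TCMC)** Let $(\mathcal A,\mathcal B)$ be a hereditary cotorsion pair of modules over an artin algebra, with $\mathcal B$ closed under filtered colimits. Then every module in $\mathcal A$ is a filtered colimit of finitely generated modules in $\mathcal A$.

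This is known under bounds on homological dimension [AST] and when the transfinite radical vanishes [Š1]. A version with countably generated modules holds in general [ŠŠ].

Counterexamples to TC were known for non-noetherian commutative rings [Ke1, BŠ] and for spectra [BHLS]. Recently Frolov [Fr] obtained one over a non-noetherian skew Laurent ring. He also announced the existence of a smooth proper counterexample, a statement proposed by Efimov. To my knowledge, no counterexample was known for a noetherian ring, a variety or a finite group, and TCMC was open.

### New results

**Theorem A.** *Let $k$ be algebraically closed of characteristic $p>0$. Let $H$ be a finite group that is not $p$-nilpotent, let $H'$ be a finite group of order divisible by $p$, and put $G=H^6\times H'$. Then TC fails for $\operatorname{StMod}kG$, already in the principal block.*

*Consequently, for any finite group $H$ and any $n\ge7$, the stable module category of the principal block of $k[H^n]$ satisfies TC if and only if $H$ is $p$-nilpotent.*

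For example, one can take $G=\mathfrak S_3^6\times C_3$ for $p=3$, or $G=\mathfrak A_4^6\times C_2$ for $p=2$.

**Corollary B.** *TCMC is false. It fails for a finite group algebra in every positive characteristic, with both $\mathcal A$ and $\mathcal B$ closed under filtered colimits.*

**Theorem C.** *Let $X$ be a smooth projective variety over an algebraically closed field.*

1. *If $\dim X=1$, then TC holds for $D_{qc}(X)$.*
2. *If $X$ is a product of two curves of genus at least two, then TC fails.*
3. *If $\dim X\ge3$, then TC fails. In particular it fails for $\mathbb P^3$.*

**Theorem D.** *Let $k$ be a field.*

1. *TC fails for $D(\Lambda)$, where $\Lambda$ is the path algebra of $1\rightrightarrows2\rightrightarrows3$ modulo one path of length two. This algebra has dimension ten and global dimension two.*
2. *TC fails for $D(kA_m\otimes kA_n)$ if $m\ge5$ and $n\ge4$. Here $A_n$ is the linearly oriented quiver with $n$ vertices.*
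3. *If $\operatorname{char}k=0$, the derived category of the $n$-th Weyl algebra satisfies TC if and only if $n\le1$.*

Thus Neeman's theorem does not extend to noncommutative noetherian rings. The theorem of Krause and Šťovíček does not extend to finite-dimensional algebras of global dimension two. The word "ideal" cannot be removed from the theorems on groups and schemes. We do not decide the remaining surfaces, such as $\mathbb P^2$.

In contrast, the implication "flat implies silting" needs no commutativity. The next result removes both hypotheses from [Š2, Theorem 4.8].

**Theorem E.** *Every right flat epimorphism of rings is a right silting epimorphism.*

### The idea

If $a,b$ are elements of a commutative ring $A$ with $ba=0$, their Čech complex is $A\to A[a^{-1}]\oplus A[b^{-1}]$. It generates a smashing subcategory, which is also generated by the compact Koszul complex. Without commutativity, the Čech complex still generates a smashing subcategory, but there may be no substitute for the Koszul complex.

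We detect this over the ring $k\langle x,y\rangle/(yx)$. Gerasimov and Sakhaev [GS] used a universal localization of this ring in their counterexample on projective modules over semilocal rings. The failure of an idempotent to lift in their example suggested our argument, although we do not use their theorem. The device of identifying vertices of a quiver by inverting arrows comes from [NRS].

## 2. Preliminaries

Everything is linear over a field $k$, except in Section 8. Modules are right modules unless stated otherwise. The category $\mathcal T$ is compactly generated, $\mathcal T^c$ is its subcategory of compact objects, and $\operatorname{Loc}$ denotes the generated localizing subcategory.

A localizing subcategory $\mathcal S$ is *smashing* if $\mathcal S^\perp$ is closed under coproducts and every object $X$ lies in a triangle
$$\Gamma X\to X\to LX\to\Gamma X[1],\qquad \Gamma X\in\mathcal S,\quad LX\in\mathcal S^\perp .$$
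Such triangles exist whenever $\mathcal S$ is generated by a set [Kr2]. For smashing $\mathcal S$, the functors $\Gamma$ and $L$ preserve coproducts, and the objects $\Gamma C$ with $C$ compact generate $\mathcal S$.

We use two standard facts.

**(F1)** [Ne2] If $\mathcal K\subseteq\mathcal T^c$, then $\operatorname{Loc}\mathcal K$ is smashing, and its compact objects are compact in $\mathcal T$. The quotient $\mathcal T/\operatorname{Loc}\mathcal K$ is compactly generated. Its compact objects are the summands of images of objects of $\mathcal T^c$.

**(F2)** [Kr1, §2] Let $H$ be a coproduct-preserving homological functor from $\mathcal T$ to a Grothendieck category. Then $H$ is the composite of $X\mapsto\operatorname{Hom}(-,X)|_{\mathcal T^c}$ with a colimit-preserving functor. In particular, $H(X)$ is the filtered colimit of the $H(C)$ over all maps $C\to X$ with $C$ compact.

Call a compactly generated category $\mathcal U$ a *retract* of $\mathcal T$ if there are exact functors $F:\mathcal U\to\mathcal T$ and $G:\mathcal T\to\mathcal U$ that preserve coproducts and compact objects and satisfy $GF\cong\mathrm{id}$. A retract of a small dg category gives a retract of its derived category.

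**Lemma 2.1.** *If $\mathcal T$ satisfies TC, then so does every retract of $\mathcal T$. So do $\operatorname{Loc}\mathcal K$ and $\mathcal T/\operatorname{Loc}\mathcal K$ for every $\mathcal K\subseteq\mathcal T^c$.*

*Proof.* Suppose that $F:\mathcal U\to\mathcal T$ preserves coproducts and compact objects. Its right adjoint $F^\rho$ then preserves coproducts. If $\mathcal S\subseteq\mathcal U$ is smashing, then $(F\mathcal S)^\perp=(F^\rho)^{-1}(\mathcal S^\perp)$. Hence $\operatorname{Loc}(F\mathcal S)$ is smashing, so it is generated by compact objects $C_i$.

For a retract, the objects $GC_i$ are compact, lie in $\mathcal S$ and generate it. For $\mathcal U=\operatorname{Loc}\mathcal K$, take $F$ to be the inclusion.

Finally, the preimage in $\mathcal T$ of a smashing subcategory of $\mathcal T/\operatorname{Loc}\mathcal K$ is smashing. The images of its compact generators generate the given subcategory. ∎

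## 3. The criterion

### A smashing subcategory

For an endomorphism $a$ of $P$, let $P[a^{-1}]$ be the homotopy colimit of $P\xrightarrow{a}P\xrightarrow{a}\cdots$.

**Lemma 3.1.** *Let $P$ be compact and let $a,b\in\operatorname{End}P$ satisfy $ba=0$. Put*
$$N=\operatorname{cone}\bigl(P\to P[a^{-1}]\oplus P[b^{-1}]\bigr).$$
*Then $Y\in(\operatorname{Loc}N)^\perp$ if and only if each group $V=\operatorname{Hom}(P,Y[i])$ satisfies*
$$V=Va\oplus Vb,\qquad a\text{ is bijective on }Va,\qquad b\text{ is bijective on }Vb.\tag{$*$}$$
*In particular, $\operatorname{Loc}N$ is smashing.*

*Proof.* Write $\lim(V,a)$ for the limit of the tower $\cdots\xrightarrow{a}V\xrightarrow{a}V$. The Milnor sequence gives a surjection
$$\operatorname{Hom}(P[a^{-1}],Y[i])\to\lim(V,a)$$
whose kernel is a $\lim^1$ term, and likewise for $b$.

If $(*)$ holds for all $i$, the towers are Mittag-Leffler, with limits $Va$ and $Vb$. So $Y$ is orthogonal to all shifts of $N$.

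Conversely, if $Y$ is orthogonal to all shifts of $N$, then $\lim(V,a)\oplus\lim(V,b)\to V$ is bijective. Thus $V=V'\oplus V''$, with $a$ bijective on $V'$ and $b$ bijective on $V''$. We have $V''a=V''ba=0$, so $Va=V'$ and $\ker a=V''$. Also $V''\subseteq Vb\subseteq\ker a$, so $Vb=V''$. This proves $(*)$.

Finally, $(*)$ is preserved by direct sums and $P$ is compact, so $\operatorname{Loc}N$ is smashing. ∎

### An obstruction to compact generation

From now on,
$$R=k\langle x,y\rangle/(yx).$$
This ring has basis $x^iy^j$ with $i,j\ge0$. It has the quotient rings $k[x]=R/Ry$ and $k[y]=R/xR$.

**Lemma 3.2.** *Let $C\in D(R)$. Suppose that $H^i(C\otimes_R^{\mathbf L}k[x])$ and $H^i(C\otimes_R^{\mathbf L}k[y])$ are finite-dimensional for each $i$. Then $y$ acts injectively on every $H^i(C)$.*

*Proof.* Put $d_i=\dim H^i(C\otimes_R^{\mathbf L}k[x])$. The map $f\otimes g\mapsto xfg$ is an isomorphism of $(R,k[y])$-bimodules $k[x]\otimes_kk[y]\cong xR$. So there is a triangle in $D(k[y])$
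$$(C\otimes_R^{\mathbf L}k[x])\otimes_kk[y]\longrightarrow C\longrightarrow C\otimes_R^{\mathbf L}k[y]\longrightarrow .$$
It shows that $H^i(C)$ is a finitely generated $k[y]$-module of rank $d_i$.

The exact sequence of left modules $0\to R\xrightarrow{\cdot y}R\to k[x]\to0$ gives
$$d_i=\dim\bigl(H^i(C)/H^i(C)y\bigr)+\dim\ker\bigl(y\mid H^{i+1}(C)\bigr).$$
The first summand is at least the rank $d_i$. So the second is zero. ∎

Call $\Phi:\mathcal T\to D(R)$ a *test functor* if it is exact, preserves coproducts, and has the following finiteness property. For every compact $C$ and every $i$, the modules $H^i(\Phi C\otimes^{\mathbf L}_Rk[x])$ and $H^i(\Phi C\otimes^{\mathbf L}_Rk[y])$ are finitely generated over $k[x]$ and $k[y]$ respectively. It suffices to check this on a set of compact generators.

For a test functor, form the Verdier quotient
$$\mathcal T_\Phi=\mathcal T^c/(\mathcal T^c\cap\ker\Phi).$$
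The induced functor $\Phi:\mathcal T_\Phi\to D(R)$ reflects isomorphisms. We identify $\operatorname{End}(R_R)$ with $R$ by left multiplication.

**Theorem 3.3.** *Let $\Phi:\mathcal T\to D(R)$ be a test functor. Suppose that $P\in\mathcal T_\Phi$ has endomorphisms $a,b$ with $ba=0$. Suppose also that the triple $(\Phi P,\Phi a,\Phi b)$ is isomorphic to the direct sum of*

- *a nonempty family of shifts of $(R,x,y)$, and*
- *a triple $(Q,e,1-e)$ with $e$ idempotent, where $Q$ may be zero.*

*Then TC fails for $\mathcal T$.*

*Proof.* By Lemma 2.1 and (F1), we may replace $\mathcal T$ by $\mathcal T/\operatorname{Loc}(\mathcal T^c\cap\ker\Phi)$. So we may assume that $P,a,b$ lie in $\mathcal T^c$. After shifting $P$, there are maps $\iota:R\to\Phi P$ and $\pi:\Phi P\to R$ with
$$\pi\iota=1,\qquad\Phi(a)\iota=\iota x,\qquad\Phi(b)\iota=\iota y.$$
Let $\mathcal S=\operatorname{Loc}N$ be the smashing subcategory of Lemma 3.1. Suppose that it is generated by compact objects.

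*Step 1: $y$ acts injectively on $H^*(\Phi S)$ for all $S\in\mathcal S$.* Let $\kappa$ be $k(x)$ or $k(y)$. One of $x,y$ acts invertibly on $\kappa$ and the other acts as zero. Computing cohomology on each summand of $(\Phi P,\Phi a,\Phi b)$ therefore gives $\Phi N\otimes^{\mathbf L}_R\kappa=0$. Hence
$$\Phi S\otimes^{\mathbf L}_R\kappa=0\qquad\text{for all }S\in\mathcal S.\tag{3.1}$$
If $S$ is compact, the modules $H^i(\Phi S\otimes^{\mathbf L}_Rk[x])$ and $H^i(\Phi S\otimes^{\mathbf L}_Rk[y])$ are finitely generated and torsion. So they are finite-dimensional, and Lemma 3.2 applies. The general case follows from (F2) applied to $\mathcal S$, since injectivity passes to filtered colimits.

*Step 2: a contradiction.* Consider the triangle
$$\Gamma P\to P\xrightarrow{\eta}LP\xrightarrow{\delta}\Gamma P[1].$$
The group $V=\operatorname{Hom}(P,LP)$ satisfies $(*)$. So there is $v'\in Vb$ with $v'b=\eta b$. Then $v=\eta-v'$ satisfies
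$$vb=0,\qquad va=\eta a.$$
The element $\Phi(\delta v)\iota\in H^1(\Phi\Gamma P)$ is killed by $y$, so it is zero by Step 1. Therefore $\Phi(v)\iota=\Phi(\eta)\rho$ for some $\rho:R\to\Phi P$. It follows that
$$\Phi(\eta)\rho y=0,\qquad\Phi(\eta)\rho x=\Phi(\eta)\iota x.$$
By (3.1), $\Phi(\eta)$ becomes invertible over both $k(x)$ and $k(y)$. So the element $r=\pi\rho\in R$ satisfies $ry=0$ in $k(y)$ and $rx=x$ in $k(x)$.

Thus $r$ maps to $0$ in $k[y]$ and to $1$ in $k[x]$. This is impossible, since the two images have the same constant term. ∎

## 4. Finite-dimensional algebras

Let $\mathcal A$ be a small $k$-linear category. We identify its objects with the representable modules in $D(\mathcal A)$. A linear functor $\phi$ from $\mathcal A$ to finitely generated free $R$-modules extends to a test functor $-\otimes^{\mathbf L}_{\mathcal A}\phi$.

**Proof of Theorem D(1).** Regard $\Lambda$ as the category with arrows $\xi,\alpha:1\to2$ and $\zeta,\beta:2\to3$, subject to $\zeta\xi=0$. Send each object to $R$, and send $\xi,\alpha,\zeta,\beta$ to $x,1,y,1$. Then $\alpha$ and $\beta$ are invertible in $\mathcal T_\Phi$. Apply Theorem 3.3 to the object $2$, with $a=\xi\alpha^{-1}$ and $b=\beta^{-1}\zeta$. ∎

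Let $\Pi$ be the seven-element poset with covering relations
$$p_1,p_2,p_3<w,\qquad p_1,p_2<v,\qquad p_1<z,\qquad v,z,p_3<t.$$
The following table embeds it as a full subposet of the grid $\{0,\dots,4\}\times\{0,\dots,3\}$, and of the cube of subsets of $\{1,\dots,6\}$.

| | $p_1$ | $p_2$ | $p_3$ | $w$ | $v$ | $z$ | $t$ |
|---|---|---|---|---|---|---|---|
| grid | $(2,0)$ | $(1,1)$ | $(0,2)$ | $(2,3)$ | $(3,1)$ | $(4,0)$ | $(4,2)$ |
| cube | $\{1\}$ | $\{2\}$ | $\{3\}$ | $\{1,2,3,4\}$ | $\{1,2,5\}$ | $\{1,6\}$ | $\{1,2,3,5,6\}$ |

**Proposition 4.1.** *Let $I$ be a poset containing $\Pi$ as a full subposet. Let $\Theta$ be a dg algebra whose cohomology is nonzero and finite-dimensional in each degree. Then TC fails for $D(kI\otimes\Theta)$.*

*Proof.* By Lemma 2.1 we may take $I=\Pi$. Define $\phi(z)=0$, and $\phi(i)=R$ for all other $i$. Send the arrow $p_1\to v$ to $x$ and the arrow $v\to t$ to $y$. Send the five arrows
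$$p_1\to w,\quad p_2\to w,\quad p_3\to w,\quad p_2\to v,\quad p_3\to t$$
to $1$. The only parallel paths in the Hasse diagram are $p_1\to v\to t$ and $p_1\to z\to t$. Both are sent to zero, so $\phi$ is a functor.

Let $\Phi$ be restriction to $D(k\Pi)$ followed by $-\otimes^{\mathbf L}_{k\Pi}\phi$. It sends the representable module $i$ to $\phi(i)\otimes\Theta\simeq\phi(i)\otimes H^*\Theta$. So it is a test functor.

In $\mathcal T_\Phi$ the object $z$ is zero, and the five arrows above identify the other six objects with a single object $P$. The arrows $p_1\to v$ and $v\to t$ become endomorphisms $a$ and $b$ of $P$. Their composite $ba$ factors through $z$, so it vanishes. Finally,
$$(\Phi P,\Phi a,\Phi b)\cong(R,x,y)\otimes H^*\Theta,$$
so Theorem 3.3 applies. ∎

Taking $I$ to be a grid and $\Theta=k$ proves **Theorem D(2)**.

## 5. Finite groups and the Krause–Solberg conjecture

**Proof of Theorem A.** By a classical theorem of Brauer, the principal block of $kH$ has a single simple module only if $H$ is $p$-nilpotent. So this block contains a nonsplit extension
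$$0\to S_0\to M\to S_1\to0$$
of nonisomorphic simple modules. Let $P_i$ be the projective cover of $S_i$, and let $\mathcal P$ be the full subcategory on $P_0,P_1$.

Both spaces $\operatorname{Hom}(P_i,M)$ are one-dimensional. The functor $\operatorname{Hom}(-,M)$ kills every map $P_1\to P_0$, because maps $P_0\to M$ have image in $S_0$. There is a map $f:P_0\to P_1$ that it does not kill, because $P_1$ maps onto $M$.

Hence the quotient of $\mathcal P$ by the ideal of maps killed by this functor is $k\{0<1\}$, and $f$ defines a section. It follows that $\mathcal P^{\otimes6}$ retracts onto $kI$, where $I=\{0<1\}^6$ is the cube.

Identify $\operatorname{StMod}kG$ with the homotopy category of acyclic complexes of projective modules. Let $T$ be a complete resolution of the trivial $kH'$-module, and let $\Theta$ be its dg endomorphism algebra. Then $H^*\Theta=\widehat H^*(H',k)$ is finite-dimensional in each degree. It is nonzero because $p$ divides $|H'|$.

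The objects
$$P_{i_1}\otimes\cdots\otimes P_{i_6}\otimes T$$
are compact and belong to the principal block of $kG$. The full dg subcategory on them is $\mathcal P^{\otimes6}\otimes\Theta$. By Keller's theorem [Ke2, §4.3], they generate a localizing subcategory equivalent to $D(\mathcal P^{\otimes6}\otimes\Theta)$. This category has $D(kI\otimes\Theta)$ as a retract. Proposition 4.1 and Lemma 2.1 now show that TC fails.

For the last assertion, if $H$ is not $p$-nilpotent, take $H'=H^{n-6}$. If $H$ is $p$-nilpotent, the principal block of $k[H^n]$ is the group algebra of a $p$-group. Every localizing subcategory of its stable module category is then a tensor ideal, and TC holds by [BIK]. ∎

**Proof of Corollary B.** Let $\mathcal S\subseteq\operatorname{StMod}kG$ be any smashing subcategory. Let $\mathcal A$ and $\mathcal B$ be the classes of modules lying in $\mathcal S$ and $\mathcal S^\perp$. For $i>0$ we have $\operatorname{Ext}^i(M,M')=\underline{\operatorname{Hom}}(M,M'[i])$, and $\mathcal S={}^\perp(\mathcal S^\perp)$. So $(\mathcal A,\mathcal B)$ is a hereditary cotorsion pair.

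For finite-dimensional $C$, the functor $\underline{\operatorname{Hom}}(C,-)$ commutes with filtered colimits of modules. By (F2), so do $\underline{\operatorname{Hom}}(C,L-)$ and $\underline{\operatorname{Hom}}(C,\Gamma-)$. Their vanishing for all $C$ defines $\mathcal A$ and $\mathcal B$ respectively. Thus both classes are closed under filtered colimits.

Now use Theorem A to choose $\mathcal S$ strictly larger than the subcategory $\mathcal S'$ generated by its compact objects. The previous paragraph applies to $\mathcal S'$ as well. So every filtered colimit of finite-dimensional modules in $\mathcal A$ lies in $\mathcal S'$, and these colimits do not exhaust $\mathcal A$. ∎

## 6. Weyl algebras, curves, and products of curves

**Lemma 6.1.** *Let $\mathcal E$ be a dg category with objects $S_1,\dots,S_5$. Suppose that its cohomology lies in degrees $0$ and $1$, that $H^0\mathcal E$ has the five identities as a basis, and that $H^1\mathcal E(S_i,S_{i+1})\ne0$ for $1\le i\le4$. Let $\mathcal E'$ be another such category. Then TC fails for $D(\mathcal E\otimes\mathcal E')$.*

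*Proof.* Take a strictly unital minimal $A_\infty$-model of $\mathcal E$. An operation $m_n$ with $n\ge3$ vanishes if one input is an identity. If all inputs have degree one, the output has degree two and again vanishes. So $\mathcal E$ is formal.

All products of degree-one classes vanish. Hence $H^*\mathcal E$ retracts onto the subcategory $\mathcal E_0$ spanned by the identities and one nonzero class from $S_i$ to $S_{i+1}$ for each $i$.

The simple $kA_5$-modules are compact generators of $D(kA_5)$, and their Ext category is $\mathcal E_0$. By the same formality argument, $\mathcal E_0$ is derived Morita equivalent to $kA_5$. So $D(kA_5\otimes kA_5)$ is a retract of $D(\mathcal E\otimes\mathcal E')$. Apply Theorem D(2) and Lemma 2.1. ∎

**Proof of Theorem D(3).** The first Weyl algebra $W_1=k\langle t,\partial\rangle/(\partial t-t\partial-1)$ is hereditary, so it satisfies TC by [KŠ].

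Let $n\ge2$. Since $W_n\cong W_n^{\mathrm{op}}$, we may use left modules. Put $S_j=W_1/W_1(\partial-jt)$. These modules are compact, and
$$\mathbf R\!\operatorname{Hom}(S_i,S_j)=\Bigl[k[t]\xrightarrow{\ d/dt+(j-i)t\ }k[t]\Bigr].$$
This complex is quasi-isomorphic to $k$ if $i=j$, and to $k[-1]$ otherwise. So $S_1,\dots,S_5$ span a dg category $\mathcal E$ as in Lemma 6.1.

By the Künneth formula, the compact $W_n$-modules $S_i\otimes S_j\otimes S_1^{\otimes(n-2)}$ span a dg category quasi-equivalent to $\mathcal E\otimes\mathcal E$. Lemmas 6.1 and 2.1 finish the proof. ∎

**Proof of Theorem C(2).** On a curve of genus $g\ge2$, two nonisomorphic line bundles of degree zero have $\operatorname{Hom}=0$ and $\dim\operatorname{Ext}^1=g-1$. Five such bundles on each factor give dg categories $\mathcal E$ and $\mathcal E'$ as in Lemma 6.1. Their external products span $\mathcal E\otimes\mathcal E'$, and we conclude as before. ∎

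**Proof of Theorem C(1).** We adapt the method of [KŠ]. The category of quasi-coherent sheaves on a smooth curve is hereditary, so every complex is the sum of its shifted cohomology sheaves. Let $\mathcal S$ be smashing. It suffices to show that each nonzero sheaf $M\in\mathcal S$ receives a nonzero map from a compact object of $\mathcal S$.

Every map from a compact object to $M$ factors through a coherent subsheaf. So by (F2) there is a coherent $F\subseteq M$ such that the map $\mathcal H^0(\Gamma F)\to\mathcal H^0(\Gamma M)=M$ is nonzero.

Put $U=\mathcal H^{-1}(LF)$, which lies in $\mathcal S^\perp$. The group $\operatorname{Hom}(LF,U[1])=\operatorname{Ext}^1(F,U)$ is a quotient of $\operatorname{Ext}^1(M,U)=0$. Since $U[1]$ is a summand of $LF$, we get $U=0$.

Therefore $\mathcal H^0(\Gamma F)$ embeds in $F$, so it is coherent and hence compact. It lies in $\mathcal S$ because it is a summand of $\Gamma F$. ∎

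## 7. Varieties of dimension at least three

We prove **Theorem C(3)**. Let $X$ be smooth and projective of dimension at least three. Consider the complex
$$B=[R\xrightarrow{x}R\xrightarrow{y}R]\qquad\text{in degrees }0,1,2.$$
We first realize $B$ in the cohomology of a sheaf on a surface in $X$. We then attach two curves to the surface. These supply the morphisms needed to turn the two differentials of $B$ into endomorphisms.

Write $\sigma^{\ge0}$ for the brutal truncation. We use the following elementary observation.

**(7.1)** Let $A$ be a commutative $k$-algebra, and let $W=[A\xrightarrow{1}A]$ in degrees $-j-1,-j$. Then $\sigma^{\ge0}(W\otimes_kB)$ is the direct sum of a contractible complex and the module $A\otimes B^j$ placed in degree zero.

Indeed, $W\otimes B$ is isomorphic to the direct sum over $i$ of the complexes $[A\otimes B^i\xrightarrow{1}A\otimes B^i]$ in degrees $i-j-1,i-j$.

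### Step 1. A sheaf on a surface

Choose a smooth irreducible closed surface $D\subset X$. By Serre vanishing, Serre duality and Riemann–Roch, we can choose a very ample line bundle $\mathcal O(1)$ on $X$ such that:

- $H^i(\mathcal O_D(j))=0$ for $i>0$ and $j\ge1$;
- $H^i(\mathcal O_D(-j))=0$ for $i<2$ and $j\ge1$;
- $u:=h^0(\mathcal O_D(3))-3h^0(\mathcal O_D(1))>0$.

Choose $s_1,s_2,s_3\in H^0(X,\mathcal O(2))$ with no common zero on $D$. Their twisted Koszul complex
$$K=[\mathcal O(-3)\to\mathcal O(-1)^{\oplus3}\to\mathcal O(1)^{\oplus3}\to\mathcal O(3)]\qquad\text{in degrees }-3,\dots,0$$
is split exact at every point of $D$. Put
$$\mathcal R=\mathcal O_X\otimes_kR,\qquad E=\sigma^{\ge0}(K\otimes_kB),\qquad\mathcal G=\mathcal H^0(E).$$
By (7.1), at each point $p\in D$ the map $\mathcal G_p\to E_p$ is a homotopy equivalence, and $\mathcal G_p$ is free over $\mathcal R_p$ of rank $1+2+1=4$. So for every coherent $\mathcal O_D$-module $F$, the complex
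$$\Psi(F):=\mathbf R\Gamma(D,F\otimes\mathcal G)\cong\mathbf R\Gamma(D,F\otimes E)$$
is perfect over $R$.

**Claim 1.** *For some $c,c'\ge0$ we have $\Psi(\mathcal O_D)\cong B^{\oplus u}\oplus R^c\oplus R^{c'}[-2]$.*

The subcomplex $E'=\sigma^{\ge0}([K^{-1}\to K^0]\otimes B)$ of $E$ has quotient $K^{-2}\otimes B^2$, placed in degree zero. The terms of $E'$ have no higher cohomology on $D$.

The map $H^0(D,K^{-1})\to H^0(D,K^0)$ is injective, since $H^0(D,K^{-2})=H^1(D,K^{-3})=0$. Its cokernel has dimension $u$. Hence (7.1) gives
$$\mathbf R\Gamma(D,E'|_D)\cong B^{\oplus u}\oplus R^c.$$
The quotient $K^{-2}\otimes B^2$ contributes $R^{c'}[-2]$. The connecting map vanishes because $B^{\oplus u}\oplus R^c$ has no cohomology in degree three. This proves Claim 1.

Choose a finite set $S$ of closed points of $D$ such that, for $1\le m\le15$, no nonzero section of $\mathcal O_D(m)$ vanishes on all of $S$.

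**Claim 2.** *Let $F=\mathcal O_D(j)$ with $j\in\{4,8,12\}$. Then $\Psi(F)$ is a finitely generated free module in degree zero, and $\Psi(F)\to\Psi(F|_S)$ is a split monomorphism.*

The complex $K(j)|_D$ is exact and its terms have no higher cohomology. So $H^0(D,K(j))$ is an exact complex of vector spaces. By (7.1), $\Psi(F)$ is a free direct summand of $H^0(D,F\otimes E^0)$.

The evaluation map $H^0(D,F\otimes E^0)\to H^0(F|_S\otimes E^0)$ is obtained from an injection of vector spaces by tensoring with $R$. So it is split injective. Its restriction to $\Psi(F)$ factors through $\Psi(F|_S)$. This proves Claim 2.

### Step 2. The test functor

Choose $g_0=1,g_1,\dots,g_\ell\in GL_4(R)$ that generate $M_4(R)$ as a $k$-algebra. The elementary matrices with off-diagonal entry $1$, $x$ or $y$ will do.

By Bertini's theorem, every finite set of closed points of $X$ lies on a smooth irreducible closed curve. Choose:

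- such a curve $Y$ with $S\subset Y$ and $Y\not\subset D$;
- distinct points $q_0,\dots,q_\ell\in Y\setminus D$;
- such a curve $Y'\ne Y$ through all the $q_i$.

This is where we use $\dim X\ge3$. The set $\Delta$ of points lying on at least two of $D,Y,Y'$ is finite.

For a closed subset $i:V\hookrightarrow X$ and a sheaf $\mathcal F$, write $\mathcal F_V=i_*i^{-1}\mathcal F$. This sheaf has the same stalks as $\mathcal F$ on $V$, and zero stalks elsewhere. Put
$$M^D=\mathcal G_D,\qquad M^Y=(\mathcal R^4)_Y,\qquad M^{Y'}=(\mathcal R^4)_{Y'}.$$
For each $z\in\Delta$ and each $V\in\{D,Y,Y'\}$ containing $z$, choose an isomorphism of $\mathcal R_z$-modules $\theta_{V,z}:M^V_z\to\mathcal R_z^4$. We require only that
$$\theta_{Y,q_i}=g_i,\qquad\theta_{Y',q_i}=1.$$
Let $M\subseteq M^D\oplus M^Y\oplus M^{Y'}$ be the subsheaf of sections whose germs at each $z\in\Delta$ agree under these isomorphisms.

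Each projection $M\to M^V$ is an isomorphism on stalks at all points of $V$. Thus $M$ is an $\mathcal R$-module that is flat over $\mathcal O_X$. We do not need it to be quasi-coherent.

Let $\mathcal T\subseteq D_{qc}(X)$ be the localizing subcategory generated by the coherent sheaves on $D$, on $Y$ and on $Y'$. These are compact because $X$ is smooth. By Lemma 2.1 it suffices to disprove TC for $\mathcal T$. Define
$$\Phi:\mathcal T\to D(R),\qquad\Phi(F)=\mathbf R\Gamma(X,F\otimes_{\mathcal O_X}M).$$
This functor preserves coproducts, since $X$ is a noetherian space of finite dimension. On coherent $\mathcal O_D$-modules it agrees with $\Psi$. On coherent sheaves on $Y$, and on those on $Y'$, it is $\mathbf R\Gamma(-)\otimes_kR^4$. So $\Phi$ is a test functor.

### Step 3. Lifting morphisms

Let $\mathcal L$ be the line bundle on $Y$ given by a general effective divisor of degree equal to the genus of $Y$. Then $H^1(\mathcal L)=0$, and $H^0(\mathcal L)$ is spanned by a section that does not vanish on $\Delta\cap Y$. So $\Phi\mathcal L=R^4$.

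For $z\in\Delta\cap Y$, consider the map from $\mathcal L$ to the skyscraper sheaf $k(z)$ that sends this section to $1$. It becomes invertible under $\Phi$, so it is invertible in $\mathcal T_\Phi$. Choose $\mathcal L'$ on $Y'$ in the same way.

The zigzag
$$\mathcal L\to k(q_i)\leftarrow\mathcal L'\to k(q_0)\leftarrow\mathcal L$$
is an endomorphism of $\mathcal L$ in $\mathcal T_\Phi$, and $\Phi$ sends it to $g_i$. Hence the map $\operatorname{End}_{\mathcal T_\Phi}(\mathcal L)\to M_4(R)$ is surjective.

Let $\mathcal C\subseteq\mathcal T_\Phi$ be the full subcategory of objects isomorphic to finite direct sums of copies of $\mathcal L$. We have shown that **$\Phi$ is full on $\mathcal C$**. Also $k(z)\in\mathcal C$ for every $z\in S$.

**Claim 3.** *For $j\in\{4,8,12\}$, the sheaf $F=\mathcal O_D(j)^{\oplus4}$ lies in $\mathcal C$.*

By Claim 2, $\Phi F$ is free of rank $4n$ for some $n$. Choose an isomorphism $\Phi F\to\Phi(\mathcal L^{\oplus n})$. It extends along the split monomorphism $\Phi F\to\Phi(F|_S)$. Since $F|_S\in\mathcal C$, the extension lifts to a morphism $F|_S\to\mathcal L^{\oplus n}$ in $\mathcal T_\Phi$.

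The composite $F\to F|_S\to\mathcal L^{\oplus n}$ becomes invertible under $\Phi$. So it is invertible in $\mathcal T_\Phi$, which proves Claim 3.

### Step 4. The two endomorphisms

The Koszul complex of $s_1^2,s_2^2,s_3^2$ gives a resolution
$$0\to\mathcal O_D\to\mathcal O_D(4)^{\oplus3}\to\mathcal O_D(8)^{\oplus3}\to\mathcal O_D(12)\to0.$$
Four copies of it give a resolution $(P^\bullet,d)$ of $\mathcal O_D^{\oplus4}$ in degrees $0,1,2$. Its terms lie in $\mathcal C$ by Claim 3.

Applying $\Phi$ termwise gives a complex $\Phi P^\bullet$ of free modules. By Claims 1 and 2 there is a homotopy equivalence $T_0\to\Phi P^\bullet$, where
$$T_0=B^{\oplus4u}\oplus R^{4c}\oplus R^{4c'}[-2].$$
The induced map $T_0\to\Phi P^\bullet\oplus\operatorname{cone}(1_{T_0})$ is a homotopy equivalence that is split injective in each degree. It therefore splits, with a contractible complement $T_1$.

The terms of $T_0$ have ranks divisible by four. So $\operatorname{cone}(1_{T_0})$ is isomorphic to a finite sum of shifts of $\Phi[\mathcal L\xrightarrow{1}\mathcal L]$. Add these copies of $[\mathcal L\xrightarrow{1}\mathcal L]$ to $P^\bullet$. Then $P^\bullet$ still has terms in $\mathcal C$, and there is an isomorphism of complexes
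$$\Phi P^\bullet\cong T_0\oplus T_1.$$

Define $R$-linear maps $\Phi P^1\to\Phi P^0$ and $\Phi P^2\to\Phi P^1$ as follows. On each copy of $B$, take the identity of $R$. On the other summands of $T_0$, take zero. On $T_1$, take a contracting homotopy.

By fullness, these maps lift to morphisms $h^1:P^1\to P^0$ and $h^2:P^2\to P^1$ in $\mathcal T_\Phi$. Put
$$a=d^0h^1,\qquad b=h^2d^1.$$
Then $ba=0$ because $d^1d^0=0$. Moreover,
$$(\Phi P^1,\Phi a,\Phi b)\cong(R,x,y)^{\oplus4u}\oplus(T_1^1,e,1-e),$$
where $e$ is the idempotent determined by the contracting homotopy. Since $u>0$, Theorem 3.3 shows that TC fails. ∎

## 8. Flat epimorphisms are silting

For a set $\Sigma$ of maps between projective right $A$-modules, let $\mathcal D_\Sigma$ be the class of modules $V$ with $\operatorname{Hom}(\sigma,V)$ surjective for all $\sigma\in\Sigma$. Let $\mathcal X_\Sigma$ be the class for which these maps are bijective.

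We use [Š2, Proposition 3.8 and Definition 3.9]: if $\mathcal D_\Sigma$ is closed under direct sums, then $\mathcal X_\Sigma=\operatorname{Mod}B'$ for a right silting epimorphism $A\to B'$.

**Proof of Theorem E.** Let $A\to B$ be a ring epimorphism with $B_A$ flat. All tensor products below are over $A$. Call a left module $U$ *torsion* if $B\otimes U=0$.

Let $\mathfrak G$ be the set of left ideals $I$ with $BI=B$. Let $\mathcal D$ be the class of right modules $V$ with $VI=V$ for all $I\in\mathfrak G$. By flatness, every torsion module is a quotient of a direct sum of modules $A/I$ with $I\in\mathfrak G$. So $V\otimes U=0$ whenever $V\in\mathcal D$ and $U$ is torsion.

*A tower for each ideal.* Fix $I\in\mathfrak G$. We construct finitely generated free left modules $\cdots\to F_1\to F_0=A$ and submodules $N_n\subseteq F_n$ such that $B\otimes N_n\to B\otimes F_0=B$ is bijective. Start with $N_0=I$.

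Given $N_n$, choose a finitely generated free module $F_{n+1}$ and a map $F_{n+1}\to N_n$ with torsion cokernel. This is possible because $B\otimes N_n$ is finitely generated. The surjection $B\otimes F_{n+1}\to B$ has a $B$-linear section, with image $W$ say. Let $N_{n+1}$ be the preimage of $W$ in $F_{n+1}$. Flatness and $B\otimes B=B$ give $B\otimes N_{n+1}\cong W$, as required.

*The silting class.* Let $\sigma_I:\bigoplus_{n\ge0}F_n^*\to\bigoplus_{n\ge1}F_n^*$ be the map for which $\operatorname{Hom}(\sigma_I,V)$ is the restriction of $1-\mathrm{shift}$ on $\prod_{n\ge0}V\otimes F_n$ to the sequences with zeroth term zero. There is an exact sequence
$$0\to\ker\operatorname{Hom}(\sigma_I,V)\to\lim(V\otimes F_n)\to V\to\operatorname{coker}\operatorname{Hom}(\sigma_I,V)\to{\lim}^1(V\otimes F_n)\to0.$$

Let $V\in\mathcal D$. For $m>n$, the map $F_m\to N_n$ has torsion cokernel. So $V\otimes F_m$ and $V\otimes N_n$ have the same image in $V\otimes F_n$. For $n=0$ this image is $VI=V$. Hence the tower is Mittag-Leffler and its limit maps onto $V$, so $\operatorname{Hom}(\sigma_I,V)$ is surjective.

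Conversely, if $\operatorname{Hom}(\sigma_I,V)$ is surjective, then the limit maps onto $V$, which forces $VI=V$. Thus $\mathcal D_\Sigma=\mathcal D$ for $\Sigma=\{\sigma_I\mid I\in\mathfrak G\}$. This class is closed under direct sums. Let $A\to B'$ be the resulting silting epimorphism.

*Identification of $B'$.* If $V$ is a $B$-module, the stable images of the tower are the groups $V\otimes N_n\cong V$. So the limit is $V$, and $V\in\mathcal X_\Sigma$. Therefore $A\to B$ factors through a ring homomorphism $B'\to B=B\otimes B'$.

This homomorphism becomes bijective under the exact functor $B\otimes-$, so its kernel and cokernel are torsion. They are also left $B'$-modules. Since $B'\in\mathcal D$, every torsion left $B'$-module $U$ satisfies $U=B'\otimes U=0$. Hence $B'\cong B$. ∎
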